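# The exact minimum number of cliques in graphs of given order and size

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $r\ge3$ we determine the exact minimum number of $r$-cliques in a large graph with $n$ vertices and $e$ edges, provided the edge density is bounded away from 1. For $r\ge4$ we also determine all extremal graphs. In this range, this proves the 1975 conjecture of Lovász and Simonovits and a conjecture of X. Liu and Pikhurko. A result of this scope was previously known only for triangles.

## 1. Introduction

Let $N_r(G)$ be the number of $r$-cliques in $G$. The Erdős–Rademacher problem [1] asks for $g_r(n,e)$, the minimum of $N_r(G)$ over graphs with $n$ vertices and $e$ edges. A graph attaining the minimum is *extremal*.

Let $\mathcal K$ be the family of graphs obtained from a complete multipartite graph by adding a triangle-free graph inside one part. Let $h_r(n,e)$ be the corresponding minimum over $\mathcal K$. Lovász and Simonovits [6] conjectured that $g_r(n,e)=h_r(n,e)$ for all $n\ge n_0(r)$.

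### Previous results

Write $t_k(n)$ for the number of edges of the $k$-partite Turán graph $T_k(n)$.

* Lovász and Simonovits [7] proved the conjecture for $t_{k-1}(n)<e\le t_{k-1}(n)+\alpha n^2$, where $\alpha=\alpha(r,k)>0$ is very small.
* Razborov [11] ($r=3$), Nikiforov [9] ($r=4$) and Reiher [12] (all $r$) determined $g_r$ asymptotically. Their bound is exact only for special pairs $(n,e)$. See [3] for a recent generalisation, which is also asymptotic.
* Pikhurko and Razborov [10] ($r=3$) and Kim, H. Liu, Pikhurko and Sharifzadeh [2] ($r\ge4$) proved stability.
* H. Liu, Pikhurko and Staden [4] proved the conjecture for $r=3$ when the density is bounded away from 1.
* X. Liu and Pikhurko [5] computed $h_r$ and conjectured the set of extremal graphs for $r\ge4$. They describe the exact problem for $r\ge4$ as "still wide open in general".

### The new result

Let $\sigma_j$ denote the $j$th elementary symmetric polynomial, with $\sigma_0=1$. Given $n$ and $e\ge1$, define $k$ by $t_{k-1}(n)<e\le t_k(n)$. Let $a_k^*$ be the least positive integer $a$ with $a(n-a)+t_{k-1}(n-a)\ge e$. Let $a_1^*\ge\dots\ge a_{k-1}^*$ be the part sizes of $T_{k-1}(n-a_k^*)$, and put $m^*=\sigma_2(a^*)-e$. Then $0\le m^*\le a_{k-1}^*-a_k^*$; see [5]. We use two families from [4, 5].

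* $\mathcal H_1^*$: Take the complete $k$-partite graph with parts $A_j$ of sizes $a_j^*$. Choose $i<k$, with $i=k-1$ if $m^*>0$. Replace the graph on $A_i\cup A_k$ by any triangle-free graph with $a_i^*a_k^*-m^*$ edges.
* $\mathcal H_2^*$: Take $a=a^*$. If $m^*=0$ and $a_1^*\ge a_k^*+2$, also allow $a=(a_2^*,\dots,a_{k-1}^*,a_1^*-1,a_k^*+1)$. From the complete $k$-partite graph with parts $A_j$ of sizes $a_j$, delete $\sigma_2(a)-e$ edges. Each deleted edge must join $A_k$ to another part of size $a_{k-1}$, and no vertex of $A_k$ may lose edges to two different parts.

In [4, 5], $\mathcal H_2^*$ also includes the $k$-partite members of $\mathcal H_1^*$. This does not change the union.

**Theorem 1.** *For every $r\ge3$ and $\varepsilon>0$ there is $n_0$ such that, for all $n\ge n_0$ and $1\le e\le\binom n2-\varepsilon n^2$,*
$$g_r(n,e)=h_r(n,e)=\sigma_r(a^*)-m^*\sigma_{r-2}(a_1^*,\dots,a_{k-2}^*).$$
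*If moreover $r\ge4$ and $e>t_{r-1}(n)$, then the extremal graphs are exactly the members of $\mathcal H_1^*\cup\mathcal H_2^*$.*

Both assertions are new for every $r\ge4$. For $r=3$ we obtain a much shorter proof of the value found in [4]. We do not treat $e=(1-o(1))\binom n2$, which remains open even for triangles. As shown in [4], the full conjecture for triangles would imply the exact formula for all $n$, including small $n$.

### Method

We follow the scheme that Mubayi [8] used to count substructures in triple systems. Stability gives an approximate partition. One then counts the copies containing exactly one "bad" edge and compares them with the copies lost to "missing" edges.

Here bad and missing edges can balance exactly, so more precision is needed. Reiher's bound is accurate to within $O(n^{r-2})$, far below the contribution of one vertex. This gives an optimality condition at *every* vertex (Lemma 5), a finite analogue of the variational conditions in [2, 9, 11, 12]. An exchange argument at two adjacent vertices (Lemma 7) then removes the main obstruction to an exact count. The division into the cases $b=c$ and $b<c$ below follows [4].

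## 2. Quoted results and a reduction

Write $c^{[j]}$ for a list of $j$ copies of $c$. For fixed $r$, define the continuous function $F$ on $[0,1/2)$ by
$$F\big(\sigma_2(c^{[k-1]},b)\big)=\sigma_r(c^{[k-1]},b)\qquad(k\ge2,\quad 0\le b\le c,\quad (k-1)c+b=1).$$
The *join* of vertex-disjoint graphs is obtained by adding all edges between them.

**Theorem A** [12]. *Every graph with $n$ vertices and $e$ edges has at least $F(e/n^2)n^r$ cliques of order $r$.*

**Theorem B** [2, 10]. *Let $k\ge r\ge3$, $0<b\le c$, $(k-1)c+b=1$ and $\gamma=\sigma_2(c^{[k-1]},b)$. Suppose that $n$-vertex graphs $G_n$ have $(\gamma+o(1))n^2$ edges and $(F(\gamma)+o(1))n^r$ cliques of order $r$. Then $G_n$ differs in $o(n^2)$ pairs from the join of*

* *$k-2$ independent sets, each of size $(c+o(1))n$, and*
* *a triangle-free graph with $(c+b+o(1))n$ vertices and $(cb+o(1))n^2$ edges.*

**Theorem C** ([7]; see also the statement in [4, Section 1]). *For $k\ge r\ge3$ there is $\alpha>0$ such that the following holds for large $n$ and $t_{k-1}(n)<e\le t_{k-1}(n)+\alpha n^2$. If $r=3$, some extremal graph lies in $\mathcal K$. If $r\ge4$, every extremal graph lies in $\mathcal K$ or is $k$-partite.*

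**Theorem D** [5]. *We have $h_r(n,e)=\sigma_r(a^*)-m^*\sigma_{r-2}(a_1^*,\dots,a_{k-2}^*)$. If $r\ge4$ and $e>t_{r-1}(n)$, the minimisers within $\mathcal K$ are exactly the members of $\mathcal H_1^*$, and every member of $\mathcal H_2^*$ also has $h_r(n,e)$ cliques of order $r$.*

Call a graph *decomposable* if it is the join of at least $k-1$ graphs $G_i$, each with fewer than $t_2(|V(G_i)|)$ edges. The main work is to prove the following.

**Proposition 2.** *Fix $k\ge r\ge3$ and $\alpha>0$. If $n$ is large and $t_{k-1}(n)+\alpha n^2\le e\le t_k(n)$, then every extremal graph is $k$-partite or decomposable.*

We first deduce Theorem 1. From now on $k\ge r$ and $h=h_r(n,e)$. For $a=(a_1,\dots,a_k)$, let $\kappa_{ij}$ be $\sigma_{r-2}$ of the entries other than $a_i,a_j$. When $a_1\ge\dots\ge a_k$, the largest of these numbers is $\kappa^*:=\kappa_{k-1,k}$.

Given a vertex partition, an edge inside a class is *bad* and a non-edge between classes is *missing*. A set is *transversal* if it meets each class at most once.

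**Lemma 3.** *Let $a_1,\dots,a_k$ be nonnegative integers with sum $n$, and suppose $D:=\sigma_2(a)-e\ge0$. In (ii) and (iii), assume $a_1\ge\dots\ge a_k$.*

(i) *For all $i\ne j$ we have $D<a_ia_j$ and $h\le\sigma_r(a)-D\kappa_{ij}$.*

(ii) *If $s\ge0$ is an integer and $D_s:=D-s(a_{k-1}-a_k+s)\ge0$, then*
$$h\le\sigma_r(a)-D\kappa^*-D_s\,(a_{k-1}+s-a_{k-2})\,\sigma_{r-3}(a_1,\dots,a_{k-3}).$$

(iii) *If $h=\sigma_r(a)-D\kappa^*$ and $a_{k-2}=a_{k-1}$, then $D\le a_{k-1}-a_k+1$.*

*Proof.* (i) Take the complete $k$-partite graph with part sizes $a$. Merging parts $i$ and $j$ shows that $\sigma_2(a)-a_ia_j\le t_{k-1}(n)<e$, so $D<a_ia_j$. Deleting $D$ edges between these parts gives a graph in $\mathcal K$ with $\sigma_r(a)-D\kappa_{ij}$ cliques of order $r$.

(ii) Put $a'=(a_1,\dots,a_{k-2},a_{k-1}+s,a_k-s)$. Then $a'_{k-1}a'_k=a_{k-1}a_k-D+D_s>0$, so all entries are positive. Moreover,
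$$\sigma_2(a')-e=D_s,\qquad \sigma_r(a')-D_s\kappa^*=\sigma_r(a)-D\kappa^*,$$
$$\kappa_{k-2,k}(a')=\kappa^*+(a_{k-1}+s-a_{k-2})\,\sigma_{r-3}(a_1,\dots,a_{k-3}).$$
Apply (i) to $a'$ and the pair $\{k-2,k\}$.

(iii) Otherwise $D_1>0$, and (ii) with $s=1$ gives $h<h$. ∎

**Lemma 4.** *If an extremal graph $G$ is decomposable or $k$-partite, then $N_r(G)=h$. If also $r\ge4$, then $G\in\mathcal H_1^*\cup\mathcal H_2^*$.*

*Proof.* Extremality gives $N_r(G)\le h$.

*Decomposable graphs.* We use a concavity argument as in [5]. Let $G_i$ have $n_i$ vertices and $e_i$ edges. Let $\Pi(f)$ be the coefficient of $X^r$ in $\prod_i(1+n_iX+f_iX^2)$. Then $N_r(G)\ge\Pi((e_i)_i)$. For integers $0\le f_i\le t_2(n_i)$, the value $\Pi(f)$ counts the $r$-cliques in a join of bipartite graphs with $n_i$ vertices and $f_i$ edges.

The function $\Pi$ is concave along any line on which two coordinates vary with constant sum. So, without increasing $\Pi$ or changing $\sum f_i$, we can make $f_i\in\{0,t_2(n_i)\}$ for all but at most one $i$. The resulting join lies in $\mathcal K$. Hence $N_r(G)=\Pi((e_i)_i)=h$.

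Let $r\ge4$. There are at least $r-1$ factors, so a triangle in some $G_i$ would give $N_r(G)>\Pi((e_i)_i)$. For the same reason the concavity is strict. If two of the $e_i$ were positive, moving one edge between them in one of the two directions would decrease $\Pi$, contradicting extremality. Thus $G\in\mathcal K$, and $G\in\mathcal H_1^*$ by Theorem D.

*$k$-partite graphs.* Let the class sizes be $a_1\ge\dots\ge a_k$, with $D$ missing pairs. The union bound and Lemma 3(i) give $N_r(G)\ge\sigma_r(a)-D\kappa^*\ge h$, so equality holds throughout. Therefore each missing pair joins classes of sizes $a_{k-1}$ and $a_k$, and no transversal $r$-set contains two missing pairs.

Let $r\ge4$. If all missing pairs join the same two classes, then $G\in\mathcal K$ and we are done. Otherwise $a_{k-2}=a_{k-1}$, and Lemma 3(iii) gives $2\le D\le a_{k-1}-a_k+1$. Thus $a_k<a_{k-1}$, and the missing pairs are arranged as in the definition of $\mathcal H_2^*$. It remains to identify $a$.

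Move all $D$ missing pairs so that they lie between the last two classes. By Theorem D the resulting graph is in $\mathcal H_1^*$, say with index $i$. Its complement has $k-2$ complete components and one non-complete component. Comparing components shows that $(a_1,\dots,a_{k-2})$ is $a^*$ with $a_i^*,a_k^*$ deleted, and that
$$a_{k-1}+a_k=a_i^*+a_k^*,\qquad a_{k-1}a_k-D=a_i^*a_k^*-m^*.$$
For fixed $x+y$, an integer has at most one representation $xy-d$ with integers $x\ge y$ and $0\le d\le x-y$, because $(x+1)(y-1)=xy-(x-y+1)$.

If $D\le a_{k-1}-a_k$, it follows that $m^*=D>0$, $i=k-1$ and $a=a^*$. Otherwise $m^*=0$, $a_i^*=a_{k-1}+1$ and $a_k^*=a_k-1$. In that case $a_i^*-1=a_{k-2}$ occurs among $a_1^*,\dots,a_{k-1}^*$, so $a_i^*=a_1^*$. Then $a$ is the second vector allowed in $\mathcal H_2^*$. ∎

*Proof of Theorem 1, assuming Proposition 2.* If $e\le t_{r-1}(n)$, all three quantities are zero. Otherwise $k\ge r$, and $k$ is bounded in terms of $\varepsilon$. For each such $k$, Theorem C and Proposition 2 together cover all values of $e$. Apply Lemma 4 and Theorem D. ∎

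## 3. Optimality conditions

Suppose Proposition 2 fails. Take a sequence of extremal graphs $G=G_n$ in its range, with $n\to\infty$, that are **neither $k$-partite nor decomposable**. Passing to a subsequence, assume $e/n^2\to\sigma_2(c^{[k-1]},b)$, where $0<b\le c$ and $(k-1)c+b=1$.

We pass to further subsequences freely. All assertions are for large $n$, and all error terms are uniform over vertices and pairs of vertices.

Write $V=V(G)$, let $\Gamma(v)$ be the neighbourhood of $v$, and abbreviate $N_j(G[X])$ to $N_j(X)$. For any two distinct vertices put $\kappa(uv)=N_{r-2}(\Gamma(u)\cap\Gamma(v))$. Define
$$\lambda=\sigma_{r-2}(c^{[k-2]})=\binom{k-2}{r-2}c^{r-2}.$$
We often use the identities
$$\sigma_{r-2}(c^{[k-3]},y)=\lambda+(y-c)\sigma_{r-3}(c^{[k-3]}),\qquad \sigma_{r-2}(c^{[k-2]},y)=\lambda+y\,\sigma_{r-3}(c^{[k-2]}).\tag{1}$$
Both coefficients of $y$ are positive, since $k\ge r$.

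**Lemma 5.**

(a) *If $uv$ is an edge and $u'v'$ is a non-edge, then $\kappa(uv)\le\kappa(u'v')$.*

(b) *$N_r(G)=F(e/n^2)n^r+O(n^{r-2})$.*

(c) *Uniformly over all $v\in V$ and $T\subseteq V$,*
$$N_{r-1}(\Gamma(v))-\lambda n^{r-2}|\Gamma(v)|\le N_{r-1}(T)-\lambda n^{r-2}|T|+o(n^{r-1}).$$

*Proof.* (a) Deleting $uv$ and then adding $u'v'$ increases $N_r$ by at most $\kappa(u'v')-\kappa(uv)$.

(b) Choose reals $x_1=\dots=x_{k-1}\ge x_k>0$ with sum $n$ and $\sigma_2(x)=e$. Then $\sigma_r(x)=F(e/n^2)n^r$. Put $\Lambda=\sigma_{r-2}(x_1,\dots,x_{k-2})$ and $\Phi=\sigma_r-\Lambda\sigma_2$, treating $\Lambda$ as a constant. For $i<k$,
$$(\partial_i-\partial_k)\Phi(x)=(x_k-x_i)(\Lambda-\Lambda)=0.$$
Let $a_i=\lfloor x_i\rfloor$ for $i<k$ and $a_k=n-\sum_{i<k}a_i$. Taylor's formula gives $\Phi(a)=\Phi(x)+O(n^{r-2})$. Also,
$$D:=\sigma_2(a)-e=(x_1-x_k)(a_k-x_k)+O(1),$$
so $-O(1)\le D\le O(n)$.

Take the complete $k$-partite graph with part sizes $a$. If $D\ge0$, delete $D$ edges between the last two parts. Otherwise add $-D$ arbitrary edges. The resulting graph has $e$ edges, and its number of $r$-cliques is
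$$\sigma_r(a)-D\Lambda+O(n^{r-2})=\sigma_r(x)+O(n^{r-2}).$$
Theorem A gives the lower bound.

(c) Differentiating the parametrisation of $F$ gives $F'=\binom{k-2}{r-2}\tilde c^{\,r-2}$ at an interior point of the $k$th branch with large-part parameter $\tilde c$. So, near the limiting density, $F'=\lambda+o(1)$ on this branch. If $b=c$, then just to the right of the branch we have $F'=\binom{k-1}{r-2}c^{r-2}+o(1)\ge\lambda-o(1)$.

The point $e/n^2$ lies on the $k$th branch. Hence, whenever $|e'-e|\le n$, part (b) gives
$$F(e'/n^2)n^r\ge N_r(G)+\lambda n^{r-2}(e'-e)-o(n^{r-1}).$$
Now apply Theorem A to the graph obtained by replacing $\Gamma(v)$ with $T\setminus\{v\}$. ∎

**Lemma 6.** *The function $\varphi(x)=\sigma_{r-1}(x)-\lambda\sigma_1(x)$ attains its minimum on $[0,c]^k$ exactly on the set $\mathcal X$ of vectors with at least $k-2$ coordinates equal to $c$ and at least one coordinate equal to $0$.*

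*Proof.* Let $\varphi_j$ be the value at a corner with $j$ coordinates equal to $c$. Then
$$\varphi_{j+1}-\varphi_j=c^{r-1}\left(\binom j{r-2}-\binom{k-2}{r-2}\right),$$
so $\varphi_j$ is least exactly for $j\in\{k-2,k-1\}$.

Since $\varphi$ is affine in each variable, $\varphi(x)$ is its expected value at a random corner whose coordinates independently equal $c$ with probabilities $x_i/c$. This corner has $j\in\{k-2,k-1\}$ with probability one exactly when $x\in\mathcal X$. ∎

## 4. Reduction to nearly complete $k$-partite graphs

By Lemma 5(b), Theorem B applies. Let $P_1,\dots,P_{k-2}$ be its independent sets, and let $J$ be its triangle-free graph, on vertex set $U$. We may assume that the independence number of $J$ is $(c'+o(1))n$ for some $c'>0$. Neighbourhoods in $J$ are independent, so all degrees in $J$ are at most $(c'+o(1))n$.

**Claim.** $c'\ge c$.

*Proof.* Suppose $c'<c$. The average degree of $J$ gives $2cb/(c+b)\le c'$, so $b<c$.

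Take any sequence of vertices $v$ and put $S=\Gamma(v)\cap U$. Consider any subsequence on which
$$|\Gamma(v)\cap P_i|/n\to x_i\quad(i\le k-2),\qquad |S|/n\to y,\qquad e(J[S])/n^2\to q.$$
The degree bound in $J$ gives
$$q\ge cb-c'(c+b-y)=c(y-c)+(c-c')(c+b-y).\tag{2}$$
In particular $q\ge c(y-c)^+$, where $t^+=\max(t,0)$. Put $x'=(x,\min(y,c),(y-c)^+)\in[0,c]^k$. Lemma 5(c), with $T=P_1\cup\dots\cup P_{k-2}$, gives
$$\varphi(x')+\big(q-c(y-c)^+\big)\sigma_{r-3}(x)\le\min\varphi.$$
Thus $x'\in\mathcal X$. Its last coordinate is at most $b<c$, so at least $k-3$ entries of $x$ equal $c$. Hence $\sigma_{r-3}(x)>0$ and $q=c(y-c)^+$. By (2), there are two possibilities.

* $y\ge c$. Then $y=c+b$, one $x_i$ is $0$, and the others equal $c$.
* $y<c$. Then $x=c^{[k-2]}$, $q=0$ and $y\le c'':=c+b-cb/c'<c$.

This holds for every limit point. We can therefore partition $V$ into classes $V_1,\dots,V_{k-1}$ with the following properties.

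* For $i\le k-2$ and $v\in V_i$, the set $\Gamma(v)$ differs from $V\setminus P_i$ in $o(n)$ vertices.
* Each $v\in V_{k-1}$ is adjacent to all but $o(n)$ vertices outside $U$. It has at most $(c''+o(1))n$ neighbours in $U$, and they span $o(n^2)$ edges.

These classes differ from $P_1,\dots,P_{k-2},U$ in $o(n)$ vertices. For $u,v$ in different classes,
$$\kappa(uv)\le\big(\sigma_{r-2}(c^{[k-3]},\max(b,c''))+o(1)\big)n^{r-2},$$
and the constant is less than $\lambda$ by (1). On the other hand, $V_{k-1}$ contains an edge, and that edge has $\kappa\ge(\lambda-o(1))n^{r-2}$. By Lemma 5(a), all pairs between classes are edges. Since $cb<(c+b)^2/4$, the graph $G$ is decomposable, a contradiction. ∎

If $J$ has maximum degree $d$, then $e(J)\le d(|U|-d)$, so $d\le(c+o(1))n$. By the claim, $J$ has an independent set $I$ of size $(c+o(1))n$. Now
$$e(J)=\sum_{u\in U\setminus I}d_J(u)-e(J-I)\le(cb+o(1))n^2-e(J-I),$$
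so $e(J-I)=o(n^2)$. Put $P_{k-1}=I$ and $P_k=U\setminus I$. Then $G$ differs in $o(n^2)$ pairs from the complete $k$-partite graph on $P_1,\dots,P_k$.

Put $x_i(v)=|\Gamma(v)\cap P_i|/n$. Lemma 5(c), with the same $T$, and Lemma 6 give:

**(P)** For every vertex $v$, the vector $x(v)$ is within $o(1)$ of a point of $\mathcal X$ whose last coordinate is at most $b$.

For a pair $uv$, put $z_i=|\Gamma(u)\cap\Gamma(v)\cap P_i|/n$. Then $\kappa(uv)=(\sigma_{r-2}(z)+o(1))n^{r-2}$.

Assign each vertex $v$ to a class $V_i$ for which $x_i(v)$ is least. By (P), this coordinate is $o(1)$. Also $|V_i\triangle P_i|=o(n)$. Since $G$ is not decomposable, some pair is missing. For that pair, two coordinates of $z$ are $o(1)$, so $\sigma_{r-2}(z)\le\lambda+o(1)$. Almost every edge between $P_{k-1}$ and $P_k$ has $\sigma_{r-2}(z)=\lambda+o(1)$. Lemma 5(a) now gives:

**(T)** Every edge has $\sigma_{r-2}(z)\le\lambda+o(1)$, and every non-edge has $\sigma_{r-2}(z)\ge\lambda-o(1)$.

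## 5. The case $b=c$

Use the classes $V_i$ just defined, relabelled so that their sizes satisfy $a_1\ge\dots\ge a_k$. Each $a_i$ is $(c+o(1))n$. Let there be $m=o(n^2)$ missing pairs and $\beta$ bad edges. Since $G$ is not $k$-partite, $\beta>0$.

By (P), each $v\in V_i$ has $o(n)$ neighbours in $V_i$. Also, for some $j\ne i$, it has only $o(n)$ non-neighbours outside $V_i\cup V_j$. Call $v$ *heavy* if it lies in at least $cn/3$ missing pairs, and *light* otherwise. For a heavy vertex $j$ is unique, and we call $\{i,j\}$ its *type*.

*A heavy vertex of type $\{i,j\}$ is adjacent to every vertex outside $V_i\cup V_j$.* Indeed, such a pair has $\sigma_{r-2}(z)\le\sigma_{r-2}(c^{[k-3]},2c/3)+o(1)$, so it is an edge by (1) and (T).

*Every bad edge has a heavy end.* Two light vertices of $V_i$ satisfy $\sum_{l\ne i}(c-z_l)\le2c/3+o(1)$. Therefore
$$\sigma_{r-2}(z)\ge\sigma_{r-2}(c^{[k-1]})-\tfrac{2c}3\sigma_{r-3}(c^{[k-2]})-o(1)=\lambda+\tfrac c3\sigma_{r-3}(c^{[k-2]})-o(1),$$
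and they are non-adjacent by (T).

Put $\mu=m/n$ and $E=\mu n^{r-3}$. A heavy vertex exists, so $c/3\le\mu=o(n)$. There are $O(\mu)$ heavy vertices. Consequently $\beta=o(m)$, and each light vertex has $O(\mu)$ neighbours in its own class. Also
$$D:=\sigma_2(a)-e=m-\beta=(1-o(1))m.$$

**Step 1.** *There are $\Omega(n^2)$ edges between $V_{k-1}$ and $V_k$ that each lie in at least $\kappa^*-O(E)$ transversal $r$-cliques.*

At least half of the vertices in each class lie in only $O(\mu)$ missing pairs. Take the edges between such vertices of $V_{k-1}$ and $V_k$. Each lies in $\kappa^*$ transversal $r$-sets, of which at most $O(\mu)n^{r-3}+mn^{r-4}=O(E)$ contain a missing pair.

**Step 2.** *If a heavy vertex has type $\{i,j\}$, then $\kappa_{ij}\ge\kappa^*-O(E)$.*

Let $v\in V_i$ be that vertex. Put $R=V\setminus(V_i\cup V_j)$ and $d=|\Gamma(v)\setminus R|$. Then $R\subseteq\Gamma(v)$ and $a_j-d\ge(c/3-o(1))n$. Let $A$ be the number of transversal $(r-1)$-subsets of $R$.

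The vertex $v$ lies in at least $A+d\kappa_{ij}-mn^{r-3}$ cliques of order $r$. Replace its neighbourhood by $R\cup V_j$. It then lies in at most $A+a_j\kappa_{ij}+\beta n^{r-3}$ of them.

Restore the number of edges by deleting $a_j-d$ edges from Step 1 that avoid $v$. Each deletion destroys at least $\kappa^*-O(E)-n^{r-3}=\kappa^*-O(E)$ transversal cliques avoiding $v$. Different deletions destroy different such cliques. Extremality gives
$$0\le(a_j-d)\big(\kappa_{ij}-\kappa^*+O(E)\big)+O(nE),$$
which proves the assertion.

**Step 3.** *$N_r(G)\ge\sigma_r(a)-D\kappa^*-O(mE)$.*

There are at least $\sigma_r(a)-m\kappa^*$ transversal $r$-cliques. Write each bad edge as $vu$ with $v$ heavy, say of type $\{i,j\}$. Let $\bar d(u)$ be the number of missing pairs at $u$. Adding to $vu$ a transversal $(r-2)$-set outside $V_i\cup V_j$ gives at least
$$\kappa_{ij}-\bar d(u)n^{r-3}-mn^{r-4}$$
cliques, each with $vu$ as its only bad edge. The sum of $\bar d(u)$ over the bad edges is $O(\mu m)$, because there are $O(\mu)$ choices for $v$. Sum over the bad edges and use Step 2.

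**Step 4.** *$(a_{k-2}-a_{k-1})/\mu\to\infty$.*

Fix any $K>0$ and take $s=\lceil K\mu\rceil$ in Lemma 3(ii). Since $a_{k-1}-a_k+s=o(n)$, we have $D_s=(1-o(1))m$. Compare Lemma 3(ii) with Step 3, using $N_r(G)\le h$. This gives $a_{k-1}+s-a_{k-2}\le C\mu$ for large $n$, with $C$ independent of $K$. As $K$ is arbitrary, the assertion follows.

**Conclusion.** For $\{i,j\}\ne\{k-1,k\}$, Step 4 gives
$$\frac{\kappa^*-\kappa_{ij}}E\ge\frac{(a_{k-2}-a_{k-1})\,\sigma_{r-3}(a_1,\dots,a_{k-3})}E\longrightarrow\infty.\tag{3}$$
By Step 2, every heavy vertex has type $\{k-1,k\}$. Hence $V_1,\dots,V_{k-2}$ contain no heavy vertices and are independent.

Suppose $uv$ is missing, with $u\in V_i$, $v\in V_j$ and $i\le k-2$. Heavy vertices are adjacent to all of $V_i$, so both $u$ and $v$ are light. They therefore have $O(\mu)$ common neighbours in $V_i\cup V_j$, and
$$\kappa(uv)\le\kappa_{ij}+O(\mu)n^{r-3}+\beta n^{r-4}=\kappa_{ij}+O(E).$$
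By (3) and Step 1, this contradicts Lemma 5(a).

So $G$ is the join of $V_1,\dots,V_{k-2}$ and $G[V_{k-1}\cup V_k]$. The last graph has $a_{k-1}a_k-D<t_2(a_{k-1}+a_k)$ edges. Thus $G$ is decomposable, a contradiction.

## 6. The case $b<c$

In this section the *type* of a vertex $v$ is an index $i\le k-1$ minimising $x_i(v)$, with ties broken arbitrarily. Put $y(v)=x_i(v)$ for this index. By (P),
$$x_l(v)=c+o(1)\quad(l\notin\{i,k\}),\qquad \min\big(y(v),x_k(v)\big)=o(1).\tag{4}$$
We derive two adjacency rules.

**(R1)** *Every edge $uv$ satisfies $y(u)+y(v)\le c+o(1)$.*

If the types differ, then $\sigma_{r-2}(z)\ge\sigma_{r-2}(c^{[k-3]},y(u)+y(v))-o(1)$. If they agree, then $\sigma_{r-2}(z)\ge\sigma_{r-2}(c^{[k-2]},(y(u)+y(v)-c)^+)-o(1)$. In either case apply (1) and (T).

**(R2)** *For each $\rho>0$ there is $\delta(\rho)\in(0,\rho)$ such that vertices $u,v$ of different types are adjacent whenever $y(u)\le c-\rho$ and $y(v)\le\delta(\rho)$.*

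Indeed, (4) applied to $u$ gives $\sigma_{r-2}(z)\le\sigma_{r-2}(c^{[k-3]},\max(c-\rho,b),\delta)+o(1)$. By (1), the constant is less than $\lambda$ when $\delta$ is small. Apply (T).

Choose $P_i^0\subseteq P_i$ with $|P_i\setminus P_i^0|=o(n)$ so that each neighbourhood of a vertex in $P_i^0$ differs from $V\setminus P_i$ in $o(n)$ vertices. Each $P_i^0$ is independent, by (1) and (T). For $i<k$, the vertices of $P_i^0$ have type $i$ and $y=o(1)$. The vertices of $P_k^0$ have $y=c+o(1)$.

**Lemma 7.** *Fix $\rho>0$. For large $n$, no edge joins vertices $u,v$ of different types with $y(u),y(v)\ge\rho$.*

*Proof.* We may assume $\rho<b$. Suppose such an edge exists, with $u$ of type $i$ and $v$ of type $j$. Split $\Gamma(u)=S\cup R$, where $S$ consists of the neighbours of type $i$ and $R$ of the others. Put
$$Q=\{t\in R:y(t)\le\delta(\rho/2)\}.$$
By (R1), both $u$ and all its neighbours have $y\le c-\rho/2$. So none of them lies in $P_k^0$. It follows that
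$$|S\setminus P_i^0|=o(n),\qquad |S|=(y(u)+o(1))n.$$
By (R2), all pairs between $P_i^0$ and $R$ are edges, and so are all pairs between $S$ and $Q$. By (R1), there are no edges between $P_k^0$ and $R\setminus Q$.

Put $p=N_{r-2}(R)$, $q=N_{r-2}(Q)$ and $\Delta=p-q$. We have $v\in R\setminus Q$. By (4), $v$ extends to an $(r-2)$-clique of $R$ using vertices from $r-3$ of the $k-3$ sets $P_l^0$ with $l\notin\{i,j,k\}$. Hence $\Delta>0$.

The adjacencies above give three facts about the number of $r$-cliques containing $u$.

1. In $G$ it is at least $N_{r-1}(R)+p|S|-\Delta|S\setminus P_i^0|$.
2. If $S$ is replaced in $\Gamma(u)$ by a set $X\subseteq P_i^0$, it becomes exactly $N_{r-1}(R)+p|X|$.
3. If $S$ is replaced by a set $X\subseteq P_k^0$, it becomes at most $N_{r-1}(R)+q|X|$.

Define $S',p',q',\Delta'$ in the same way for $v$. The same facts hold for $v$, and $\Delta'>0$. Put $\ell=\lfloor\rho n/2\rfloor$. We make two changes.

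First, replace $S'$ in $\Gamma(v)$ by $\ell$ vertices of $P_k^0$. By facts 1 and 3 for $v$, the change in $N_r$ is at most
$$-(|S'|-\ell)p'-\ell\Delta'+o(n)\Delta'.$$
Only pairs between $v$ and $S'\cup P_k^0$ have been altered. This leaves $\Gamma(u)$, all pairs meeting $P_i^0$, and all pairs inside $S\cup Q$ unchanged. Inside $R$ it only deletes edges. So facts 1 and 2 still hold for $u$, with $p$ replaced by some $\tilde p\in[q,p]$ and $\Delta$ by $\tilde p-q$.

Second, replace $S$ in $\Gamma(u)$ by $|S|+|S'|-\ell$ vertices of $P_i^0$. There are enough such vertices, because (R1) bounds this number by $(c-\rho/2+o(1))n$. The change in $N_r$ is at most
$$(|S'|-\ell)p+o(n)\Delta.$$

The final graph has $e$ edges, so extremality gives
$$(|S'|-\ell)(p-p')\ge\ell\Delta'-o(n)(\Delta+\Delta').$$
Since $(\rho/2-o(1))n\le|S'|-\ell\le n$, we obtain
$$p-p'\ge\tfrac\rho2\Delta'-o(\Delta+\Delta').$$
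Interchanging $u$ and $v$ gives $p'-p\ge\frac\rho2\Delta-o(\Delta+\Delta')$. The sum of these two inequalities contradicts $\Delta+\Delta'>0$. ∎

### The final partition

Pass to a subsequence on which, for each $i<k$, the limit
$$\omega_i=\lim_{n\to\infty}\ \max\{\min(y(v),c-y(v)):v\text{ has type }i\}$$
exists. Fix $\rho\in(0,c/2)$ smaller than every positive $\omega_i$, and put $\eta=\min(\delta(\rho),b^2/10)$. Redefine the classes by
$$V_i=\{v:v\text{ has type }i,\ y(v)\le\eta\}\quad(i<k),\qquad V_k=\{v:y(v)>\eta\}.$$
Then $P_i^0\subseteq V_i$ for all $i$. Relabel the first $k-1$ indices so that the class sizes satisfy $a_1\ge\dots\ge a_k$.

By (R2), there are no missing pairs among $V_1,\dots,V_{k-1}$. For $i<k$, let $M_i$ be the number of missing pairs between $V_i$ and $V_k$.

The two ends of a bad edge have the same type. For edges in $V_k$ this is Lemma 7. Call this common type the type of the edge, and let $\beta_i$ be the number of bad edges of type $i$.

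**Lemma 8.** *Both ends of a bad edge of type $i$ are adjacent to every vertex outside $V_i\cup V_k$. Moreover, $\beta_i\le(b/2)M_i$.*

*Proof.* The first assertion is already known for edges in $V_i$. Let $uv$ be a bad edge of type $i$ in $V_k$. By (R1),
$$\eta<y(u),\,y(v)\le c-\eta+o(1),$$
so $\omega_i>0$. Hence some vertex $w$ of type $i$ has $\rho\le y(w)\le c-\rho$.

Every $t\notin V_i\cup V_k$ is adjacent to $w$ by (R2). Lemma 7, which holds for every fixed positive parameter, then gives $y(t)=o(1)$. Now (R2) with parameter $\eta/2$ shows that $t$ is adjacent to $u$ and $v$.

For the second assertion, consider a bad edge of type $i$.

* If it lies in $V_k$, each end has at least $(\eta-o(1))n$ non-neighbours in $V_i$. By (4), each end has $o(n)$ neighbours in $V_k$.
* If it lies in $V_i$, then $z_k=o(1)$ by (1), (4) and (T). So one end has at least $(b/2-o(1))n$ non-neighbours in $V_k$. That end has at most $(\eta+o(1))n$ neighbours in $V_i$.

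In either case, at some end the number of bad edges is at most $b/4$ times the number of missing $V_i$–$V_k$ pairs. Summing over these vertices gives $\beta_i\le(b/4)\cdot2M_i$. ∎

### The exact count

Put $D=\sigma_2(a)-e=\sum_{i<k}(M_i-\beta_i)$. By Lemma 8, each term is nonnegative, and it is positive when $M_i>0$.

By the union bound, there are at least $\sigma_r(a)-\sum_{i<k}M_i\kappa_{ik}$ transversal $r$-cliques. By Lemma 8, a bad edge of type $i$ forms an $r$-clique with each of the $\kappa_{ik}$ transversal $(r-2)$-sets outside $V_i\cup V_k$. These cliques contain exactly one bad edge each, so none is counted twice. Using Lemma 3(i),
$$h\ \ge\ N_r(G)\ \ge\ \sigma_r(a)-\sum_{i<k}(M_i-\beta_i)\kappa_{ik}\ \ge\ \sigma_r(a)-D\kappa^*\ \ge\ h.$$
Equality holds throughout, which has three consequences:

(E1) Every $r$-clique is of one of the two kinds just counted.

(E2) No transversal $r$-set contains two missing pairs.

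(E3) If $M_i>0$, then $a_i=a_{k-1}$.

Since $G$ is not $k$-partite, it has a bad edge $uv$, say of type $i$. Thus $M_i>0$ and $D>0$.

Suppose $M_j=0$ for all $j\ne i$. Then $G$ is the join of $k-2$ independent sets and $G[V_i\cup V_k]$, which has $a_ia_k-D<t_2(a_i+a_k)$ edges. This makes $G$ decomposable. Hence $M_j>0$ for some $j\ne i$. By (E3), $a_{k-2}=a_{k-1}$, and Lemma 3(iii) gives
$$D\le(c-b+o(1))n.\tag{5}$$

If $u,v\in V_k$, then (R1) gives
$$M_i\ge(2c-y(u)-y(v)-o(1))n\ge(c-o(1))n.$$
Therefore $D\ge(1-b/2)M_i\ge(c-b/2-o(1))n$, contradicting (5).

If $u,v\in V_i$, choose $w\in V_k$ with a non-neighbour in $V_j$. By (E2), $w$ is adjacent to every vertex outside $V_j\cup V_k$. Add to $u,v,w$ one vertex from each of $r-3$ of the $k-3$ classes $V_l$ with $l\notin\{i,j,k\}$. The result is an $r$-clique. Its only bad edge is $uv$, and it contains the further vertex $w\in V_k$. This contradicts (E1).

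Both $b=c$ and $b<c$ are therefore impossible. This proves Proposition 2, and with it Theorem 1. ∎

## References

[1] P. Erdős, Some theorems on graphs, *Riveon Lematematika* 9 (1955), 13–17.

[2] J. Kim, H. Liu, O. Pikhurko and M. Sharifzadeh, Asymptotic structure for the clique density theorem, *Discrete Analysis* 2020:19.

[3] H. Li, H. Liu and Y. Zhang, A higher-order clique density theorem, arXiv:2607.06545.

[4] H. Liu, O. Pikhurko and K. Staden, The exact minimum number of triangles in graphs with given order and size, *Forum Math. Pi* 8 (2020), e8.

[5] X. Liu and O. Pikhurko, A note on extremal constructions for the Erdős–Rademacher problem, *Combin. Probab. Comput.* 34 (2025), 52–62.

[6] L. Lovász and M. Simonovits, On the number of complete subgraphs of a graph, *Proc. Fifth British Combinatorial Conference* (Aberdeen, 1975), 431–441.

[7] L. Lovász and M. Simonovits, On the number of complete subgraphs of a graph II, *Studies in Pure Mathematics*, Birkhäuser, 1983, 459–495.

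[8] D. Mubayi, Counting substructures II: triple systems, arXiv preprint, 2009. See also Counting substructures II: hypergraphs, *Combinatorica* 33 (2013), 591–612.

[9] V. Nikiforov, The number of cliques in graphs of given order and size, *Trans. Amer. Math. Soc.* 363 (2011), 1599–1618.

[10] O. Pikhurko and A. Razborov, Asymptotic structure of graphs with the minimum number of triangles, *Combin. Probab. Comput.* 26 (2017), 138–160.

[11] A. Razborov, On the minimal density of triangles in graphs, *Combin. Probab. Comput.* 17 (2008), 603–618.

[12] C. Reiher, The clique density theorem, *Ann. of Math.* 184 (2016), 683–707.
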